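\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,stmaryrd,enumerate,hyperref}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Kp}{\mathcal{K}_p}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\LL}{\mathsf{L}}
\newcommand{\Tb}{\overline{T}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\len}{length}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Fr}{Fr}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
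\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}
\title{Non-vanishing and $p$-adic size of almost all twists of order $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that the central $L$-value of a holomorphic newform of even weight is non-zero for $100\%$ of its twists by Dirichlet characters of odd prime order $p$, given a large image hypothesis and Kato's main conjecture for the untwisted form. For every elliptic curve over $\Q$ this settles the density form of the David--Fearnley--Kisilevsky conjecture, unconditionally, for a set of primes $p$ of density one. We also show that the $p$-adic valuations of the central values obey a Gaussian law. The proof studies the determinant of a Selmer matrix on cubes of characters, one $p$-adic digit at a time.
\end{abstract}
\maketitle

\section{Introduction}
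The central values in a family of $L$-functions are expected to be almost always non-zero, unless a root number forces them to vanish. The model case is Goldfeld's conjecture on the quadratic twists of an elliptic curve $E/\Q$. Keating and Snaith \cite{KS} refined it to the prediction that
\[
\frac{\log L(E,\chi,1)+\frac12\log\log X}{\sqrt{\log\log X}}
\]
is asymptotically a standard Gaussian, as $\chi$ runs over the quadratic characters of conductor at most $X$ for which the root number is $+1$.

Now let $p$ be an odd prime, write $\ff_\chi$ for the conductor of $\chi$, and put
\[
\Kp(X):=\{\chi\text{ primitive Dirichlet character of order }p:\ \ff_\chi\le X\}.
\]
This family has about $c_pX$ members and there is no root number obstruction. David, Fearnley and Kisilevsky \cite{DFK} conjectured that its central values rarely vanish, and in particular that
\begin{equation}\label{eq:DFK}
\lim_{X\to\infty}\frac{\#\{\chi\in\Kp(X):L(E,\chi,1)\ne0\}}{\#\Kp(X)}=1.
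\end{equation}
Archimedean methods do not yet give even a first moment here. On the other hand, the values $L(E,\chi,1)/\Omega_E^+$ are algebraic, so they have a $p$-adic valuation $v_p$, normalized by $v_p(p)=1$. One is led to ask for the $p$-adic size of a typical member of the family. Any finite answer contains \eqref{eq:DFK}.

\subsection{Previous results on twists of fixed order}
\subsubsection{Congruences and horizontal measures}
Fearnley, Kisilevsky and Kuwata \cite{FKK} treated the case where $L(E,1)/\Omega_E^+$ is a $p$-adic unit. Kriz and Nordentoft \cite{KN1} introduced horizontal $p$-adic $L$-functions, and used them to find $\gg X/(\log X)^{\kappa}$ non-vanishing twists, for some $\kappa<1$, in much greater generality. Fischer and Nordentoft \cite{FN} obtained bounds of this shape for several newforms at once. In \cite{KN2}, Kriz and Nordentoft computed the $p$-adic valuation of weighted moments of the same values, in terms of an invariant $\mu$ which is finite exactly when some twist is non-zero.

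A horizontal measure sees conductors built from Taylor--Wiles primes and finitely many others. A typical conductor has $\asymp\log\log X$ other prime factors, which accounts for the lost power of $\log X$. To our knowledge a positive proportion in \eqref{eq:DFK} was not known for any pair $(E,p)$.

\subsubsection{Selmer groups in twist families}
On the algebraic side, Mazur and Rubin \cite{MR18} found many cyclic extensions with no new points. The first layer of the Selmer group is studied in \cite{KMR,KP}. Smith \cite{Smith} determined the distribution of $p^\infty$-Selmer groups in many families of twists of degree $p$. As far as we know, his hypotheses exclude the present family, in which the residual representation is self-dual but the twists are not. For quadratic twists, a proof of the analytic form of Goldfeld's conjecture has recently been announced in \cite{OA}.

\subsection{Almost all twists of order $p$}
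We first describe our result for elliptic curves.

\begin{theorem}\label{thm:E}
Let $E/\Q$ be an elliptic curve, of any rank, and let $p$ be a prime of good reduction. Then \eqref{eq:DFK} holds in each of the following cases:
\begin{enumerate}
\item $p\ge5$ is ordinary and $G_\Q\to\mathrm{GL}(E[p])$ is surjective;
\item $E$ is semistable and $p\ge11$;
\item $E$ has complex multiplication and $p$ is odd.
\end{enumerate}
In particular, for every $E/\Q$ it holds for a set of primes $p$ of density one.
\end{theorem}

In the first two cases we find that $(p-1)v_p(L(E,\chi,1)/\Omega_E^+)$ is asymptotically Gaussian on $\Kp(X)$, with mean and variance
\begin{equation}\label{eq:meanvar}
\frac{p^2+1}{p^3-p}\log\log X\qquad\text{and}\qquad\frac{p^2+3}{p^3-p}\log\log X.
\end{equation}
This is a $p$-adic counterpart of the prediction of Keating and Snaith.

\subsubsection{Statement of results}
Let $f=\sum a_f(n)q^n$ be a newform of even weight $k\ge2$, level $N$ and trivial nebentypus. Put $L(f,\chi,s)=\sum a_f(n)\chi(n)n^{-s}$, and let $\Omega_f^+$ be a period for which $L(f,\chi,k/2)/\Omega_f^+$ is algebraic for even $\chi$. Fix an embedding $\overline\Q\hookrightarrow\C_p$. Let $\Oo_f$ be the ring of integers of the completed Hecke field and $\F$ its residue field. Let $\rho\colon G_\Q\to\mathrm{GL}(T)$ be the Galois representation of $f$ on an $\Oo_f$-lattice of rank two, twisted so that $\det\rho$ is the cyclotomic character. Write $\overline\rho$ for the action on $\Tb=T\otimes\F$.

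\begin{definition}
An odd prime $p$ is \emph{admissible for $f$} if $\Oo_f$ is unramified over $\Z_p$, and $\overline\rho(G_\Q)$ contains $-1$ and generates $\End_\F(\Tb)$ as an additive group.
\end{definition}

All but finitely many primes are admissible (Section \ref{sec:hyp}). Put $d(\ell)=\dim_\F H^0(\Q_\ell,\Tb)$ for $\ell\nmid Np$, and $d(\ell)=0$ for $\ell\mid Np$. Let $A_i>0$ be the average of $(\dim_\F\ker(g-1))^i$ over $g\in\overline\rho(G_{\Q(\mu_p)})$. By \emph{Kato's main conjecture for $f$} we mean \cite[Conjecture 12.10]{Kato} on the branch containing the central value; see Section \ref{sec:kato}.

\begin{theorem}\label{thm:main}
Let $p$ be admissible for $f$, and assume one of the following:
\begin{enumerate}[\rm(a)]
\item $p\ge5$, the image of $\rho$ contains $\mathrm{SL}_2(\Z_p)$ in some basis, and Kato's main conjecture holds for $f$;
\item $p\nmid N$, Kato's main conjecture holds for $f$, and the fine Selmer group of $T$ over the cyclotomic $\Z_p$-extension has $\mu$-invariant zero;
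\item $f$ has complex multiplication.
\end{enumerate}
Then $L(f,\chi,k/2)\neq0$ for a proportion $1-o(1)$ of the $\chi\in\Kp(X)$.

Furthermore, in cases {\rm(a)} and {\rm(b)} there is for every $\eps>0$ a constant $C$ such that, for $X$ large, a proportion at least $1-\eps$ of the $\chi\in\Kp(X)$ satisfy
\begin{equation}\label{eq:size}
\Bigl|(p-1)\,v_p\Bigl(\frac{L(f,\chi,k/2)}{\Omega_f^+}\Bigr)-\sum_{\ell\mid\ff_\chi}d(\ell)\Bigr|\le C.
\end{equation}
In these cases the distribution on $\Kp(X)$ of
\begin{equation}\label{eq:gauss}
\frac{(p-1)\,v_p(L(f,\chi,k/2)/\Omega_f^+)-A_1\log\log X}{\sqrt{A_2\log\log X}}
\end{equation}
converges to the standard Gaussian.
\end{theorem}

The main step needs no main conjecture. Let $s(\chi)\le\infty$ be the length of the Bloch--Kato Selmer group of the twist by $\chi$, defined in Section \ref{sec:sel}.

\begin{theorem}\label{thm:selmer}
Let $p$ be admissible for $f$ and let $\eps>0$. There is a constant $C$ such that, for $X$ large, $s(\chi)\le C$ for a proportion at least $1-\eps$ of the $\chi\in\Kp(X)$.
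\end{theorem}

\begin{remark}
If Theorem \ref{thm:main} applies to $f_1,\dots,f_n$ at $p$, then their twists are simultaneously non-zero for $100\%$ of $\chi$. Pick one such $\chi$ of conductor prime to $p$ and to the levels. The last part of \cite[Theorem 1.1]{KN2} then gives $\mu<\infty$ for the $p$-adic moments of $f_1,\dots,f_n$, along every sequence of primes allowed there which contains the prime factors of $\ff_\chi$. No assumption on the untwisted central values is needed.
\end{remark}

\begin{remark}
The conjectures in \cite{DFK} also predict the size of the exceptional set, and we obtain no rate of convergence in \eqref{eq:DFK}. We do not treat primes at which $\Tb$ is reducible. For forms without complex multiplication we rely on the main conjecture, whose known cases are recalled in Section \ref{sec:hyp}.
\end{remark}

\begin{remark}\label{rem:method}
To prove Theorem \ref{thm:selmer} we exchange $m$ Taylor--Wiles primes in the conductor for nearby ones, which produces a cube of $2^m$ characters. All their Selmer groups are controlled by one matrix over a group ring, as in \cite{KN1}. We can describe this matrix only modulo a uniformizer, where it turns out to be random. This is enough, because the terms of degree $j$ of the reduction govern the $j$-th digit of \emph{every} lift (Lemma \ref{lem:digit}).

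Varying primes in a grid, taking iterated differences and applying bilinear estimates are ideas of Smith \cite{Smith}. Lemma \ref{lem:digit} takes the place of his higher Cassels--Tate pairings and governing expansions. The passage to $L$-values rests on \cite{Kato,MR04}. Transporting a main conjecture along a congruence goes back to \cite{GV}, and doing so with Kolyvagin systems to \cite{KKS}. For elliptic curves, the equivariant divisibilities of \cite{Kataoka,BB} are closely related to our Proposition \ref{prop:transfer}.
\end{remark}

\section{Recollections on Selmer groups, zeta elements and characters}
In this section we fix notation and collect the known results that we use. From now on $p$ is admissible for $f$, and implied constants may depend on $f$ and $p$.

\subsection{Selmer groups of twists}\label{sec:sel}
Let $\zeta$ be a primitive $p$-th root of unity and $\Oo=\Oo_f[\zeta]$. This ring has uniformizer $\pi=\zeta-1$ and residue field $\F$, and we put $v_\pi=(p-1)v_p$. We identify Dirichlet characters with Galois characters. For $\chi^p=1$ put
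\[
T_\chi=T\otimes\Oo(\chi),\qquad V_\chi=T_\chi[1/p],\qquad W_\chi=V_\chi/T_\chi.
\]
Then $W_\chi[\pi]=\Tb$, and the Cartier dual of $T_\chi$ is $W_{\overline\chi}$. Let $K$ be the field cut out by $\overline\rho$; it contains $\mu_p$. For a finite set of primes $\Sigma$, let $G_\Sigma$ be the Galois group of the maximal extension of $\Q$ unramified outside $\Sigma\cup\{\infty\}$.

By purity (at $p$, see \cite{Saito}), no finite order twist of $T[1/p]$ has non-zero invariants under a decomposition group. Hence $H^0(\Q_v,W_\chi)$ is finite for every prime $v$, and $H^1(\Q_v,V_\chi)=0$ for $v\ne p$. The space $H^1(\Q_p,V_\chi)$ has dimension two, and its Bloch--Kato subspace is a line. Let $H^1_f(\Q_p,W_\chi)$ be the image of this line, and put $H^1_f(\Q_v,W_\chi)=0$ for $v\neq p$. Let $\Sel(\chi)\subset H^1(\Q,W_\chi)$ be the group defined by these local conditions, and put
\[
s(\chi)=\len_\Oo\Sel(\chi).
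\]
Conjugating the coefficients shows that $s(\chi)=s(\overline\chi)$.

Let $\Lc_v(\chi)\subset H^1(\Q_v,\Tb)$ be the preimage of $H^1_f(\Q_v,W_\chi)$. It depends only on the restriction of $\chi$ to $G_{\Q_v}$.

\begin{lemma}\label{lem:local}
We have $\dim\Lc_v(\chi)=\frac12\dim H^1(\Q_v,\Tb)$. If $v\nmid Np$ and $\chi$ is ramified at $v$, then $\Lc_v(\chi)$ is a complement to the unramified subspace $H^1_{\rm ur}(\Q_v,\Tb)$.
\end{lemma}
\begin{proof}
Put $h=\dim H^0(\Q_v,\Tb)$. The surjection $H^1(\Q_v,\Tb)\to H^1(\Q_v,W_\chi)[\pi]$ has kernel $H^0(\Q_v,W_\chi)/\pi$, which has dimension $h$. So $\dim\Lc_v(\chi)$ is $h$ for $v\ne p$ and $h+1$ for $v=p$. Local duality and the Euler characteristic formula give the first claim.

In the ramified case $H^0(\Q_v,W_\chi)\subset\Tb$. Let $\tau$ generate tame inertia. The connecting map sends $w$ to a cocycle whose value at $\tau$ is $\frac{\chi(\tau)-1}{\pi}w$. This is non-zero if $w\ne0$, so the class is ramified.
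\end{proof}

A prime $\ell\nmid Np$ with $\ell\equiv1\bmod p$ is a \emph{Taylor--Wiles prime} if $d(\ell)=0$, and a \emph{Kato prime} otherwise. Both kinds have positive density, as the Frobenius elements $-1$ and $1$ show. If $\ell$ is a Taylor--Wiles prime and $F_w/\Q_\ell$ is a Galois $p$-extension, then $H^0(F_w,\Tb)=0$. Hence also
\begin{equation}\label{eq:TW}
H^1(F_w,\Tb)=0.
\end{equation}

\begin{lemma}\label{lem:surj}
Let $M\supset K$ be a finite Galois extension of $\Q$ such that a central element of $\Gal(M/\Q)$ acts on $\Tb$ as $-1$. Then every non-zero class in $H^1(\Q,\Tb)$ restricts to a surjective homomorphism $G_M\to\Tb$.
\end{lemma}
\begin{proof}
The central element forces $H^1(M/\Q,\Tb)=0$, so the restriction is non-zero. Its image is a Galois stable additive subgroup, which is all of $\Tb$ by admissibility.
\end{proof}

The group $H^1(G_\Sigma,\Tb)$ is finite for $\Sigma=\{\ell\mid Np\}$. By the lemma and Chebotarev's theorem, finitely many further primes detect all its non-zero classes. We may therefore fix a finite set $S\supset\{\ell\mid Np\}$ such that
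\begin{equation}\label{eq:S}
H^1(G_S,\Tb)\to\textstyle\bigoplus_{v\in S}H^1(\Q_v,\Tb)\quad\text{is injective.}
\end{equation}

\subsection{Kato's zeta elements}\label{sec:kato}
Let $\Gamma$ be the Galois group of the cyclotomic $\Z_p$-extension of $\Q$ and put $\Lambda=\Oo\llbracket\Gamma\rrbracket$. Fix $\chi$ of order $p$, and let $\Sigma$ be the set of primes dividing $Np\ff_\chi$. For $\phi\in\{1,\chi\}$ put $\mathbf H^i_\phi=H^i(G_\Sigma,T_\phi\otimes\Lambda)$, with the tautological action on $\Lambda$.

By \cite[Theorem 12.4]{Kato}, $\mathbf H^1_\phi$ is free of rank one and $\mathbf H^2_\phi$ is torsion. Let $\Delta_\phi$ be a generator of $\mathrm{char}(\mathbf H^2_\phi)\cdot\mathbf H^1_\phi$.

\begin{theorem}[Kato]\label{thm:kato}
Suppose that $p\ge5$ or $p\nmid N$. There are non-zero zeta elements $z_\phi\in\mathbf H^1_\phi[1/p]$, for $\phi\in\{1,\chi\}$, with the following properties.
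\begin{enumerate}
\item We have $z_\phi=u_\phi\Delta_\phi$ with $u_\phi\in\Lambda[1/p]$.
\item The image of $z_\phi$ in $H^1(\Q_p,V_\phi)$ has dual exponential
\[
\bigl(L_\Sigma(f,\phi,k/2)/\Omega_f^+\bigr)\,\omega_f.
\]
Here $L_\Sigma$ has the Euler factors at $\Sigma$ removed, and $\omega_f$ is a basis of $\mathrm{Fil}^0D_{\rm dR}(T[1/p])$ which does not depend on $\chi$.
\item There is an Euler system for $T$, defined over the abelian $p$-extensions of $\Q$ unramified at a finite set of primes disjoint from $\Sigma$, whose twist by $\phi$ has Iwasawa class $e_\phi z_\phi$. Here $e_\phi\in\Lambda$ and $e_1\equiv e_\chi\not\equiv0\pmod\pi$.
\end{enumerate}
\end{theorem}

We indicate where this is found in \cite{Kato}. The element $z_\phi$ is that of Theorem 12.5 for the newform attached to the twist of $f$, with the Euler factors at $\Sigma\setminus\{p\}$ removed, and scaled by a constant so that its reciprocity law involves the period of $f$. Removing these factors multiplies $z_\phi$ and $\Delta_\phi$ by the same element, up to a unit (cf.\ \cite[Proposition 2.4]{GV}). Parts (1) and (2) are then Theorem 12.5(3) and (1). The exceptional local term in Theorem 12.5(3) occurs only for potentially multiplicative reduction, and for $p\ge5$ it lies on another branch.

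For (3), take the classes (8.1.3) and Example 13.3, for a Manin symbol generating the relevant eigenspace of the lattice (Theorem 13.6). Choose the auxiliary integers $c,d>1$ congruent to $1$ modulo $N$ and prime to $6Np\ff_\chi$. As in Lemma 13.10, the reciprocity laws (Theorems 6.6 and 9.7) show that $e_\phi$ is a product of two factors of the shape $c^2-c^i(\phi(c)[c])^{\pm1}$, one for $c$ and one for $d$, where $1\ne[c]\in\Gamma$. For twists of Euler systems see \cite[Section 2.4]{Rubin}.

In this notation Kato's main conjecture for $f$ says that $u_1\in\Lambda^\times$. The condition on the fine Selmer group in (b) says that $\mathbf H^2_1/\pi$ is finite. Neither statement depends on $\Sigma$.

\subsection{Characters and primes}
Throughout we write
\[
\LL=\log\log X.
\]

\begin{lemma}\label{lem:count}
We have $\#\Kp(X)\sim c_pX$ with $c_p>0$. Let $\chi$ be uniformly distributed on $\Kp(X)$.
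\begin{enumerate}
\item For distinct primes $\ell,\ell'$ we have $\Pr(\ell\ell'\mid\ff_\chi)\ll1/(\ell\ell')$.
\item Let $g$ be a function with values in $\{0,1,2\}$, possibly depending on $X$, supported on the primes $\ell\le X$ with $\ell\equiv1\bmod p$. Put $m_i=\sum_\ell g(\ell)^i(p-1)/\ell$. If $m_2\gg\log\LL$, then $(\sum_{\ell\mid\ff_\chi}g(\ell)-m_1)/\sqrt{m_2}$ converges in law to the standard Gaussian.
\end{enumerate}
\end{lemma}
\begin{proof}
We have
\[
\sum_{\chi^p=1}\ff_\chi^{-s}=(1+(p-1)p^{-2s})\prod_{\ell\equiv1\,(p)}(1+(p-1)\ell^{-s}).
\]
This is $\zeta_{\Q(\mu_p)}(s)$ times an Euler product which converges absolutely for $\Re s>1/2$. Let $D$ be a product of $r$ distinct primes $\equiv1\bmod p$. Imposing $D\mid\ff_\chi$ replaces the factor at each $\ell\mid D$ by $(p-1)\ell^{-s}$. Convolving with the classical count of ideals of $\Q(\mu_p)$ gives, for some $\delta>0$,
\[
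\#\{\chi\in\Kp(X):D\mid\ff_\chi\}=c_pX\prod_{\ell\mid D}\frac{p-1}{\ell+p-1}+O_r(X^{1-\delta}).
\]
Part (1) follows from the case $D=1$ by removing the components at $\ell$ and $\ell'$.

For (2), discard the primes above $X^{1/\log\log\LL}$. This changes the sum and the $m_i$ by $O(\log\log\LL)$. By the display, each centred moment of the remaining sum differs by $o(1)$ from that of a sum of independent bounded variables, with mean $m_1+O(\log\log\LL)$ and variance $m_2+O(\log\log\LL)$. The method of moments concludes the proof.
\end{proof}

A \emph{cell} is an interval $(y,(1+\LL^{-2})y]$, where $y$ is an integral power of $1+\LL^{-2}$. We say that the cell \emph{starts at} $y$.

\begin{lemma}\label{lem:cheb}
Let $M\supset K$ be Galois over $\Q$, with $[M:K]$ odd and bounded, and let $\mathcal C$ be a conjugacy class of $\Gal(M/\Q)$. Consider a cell starting at $y$, where $\log y\ge\LL^2$ and $(\log|\disc M|)^2=o(\log y)$. The number of primes in the cell with Frobenius in $\mathcal C$ is
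\[
(1+O(\LL^{-2}))\frac{\#\mathcal C}{[M:\Q]}\int_y^{(1+\LL^{-2})y}\frac{dx}{\log x}.
\]
\end{lemma}
\begin{proof}
By \cite[Theorem 1.3]{LO} the error is $O(y^\beta+ye^{-c\sqrt{\log y}})$, where $\beta$ is a possible exceptional simple real zero of $\zeta_M$. By \cite[Theorem 3]{Stark}, $\beta$ is a zero of the zeta function of a quadratic subfield of $M$. Such a field lies in the fixed field $K$, so $\beta$ is bounded away from $1$.
\end{proof}

We also need a standard bilinear estimate.

\begin{lemma}\label{lem:bilinear}
Let $n\geq1$ and $2\le y\le y'$. Let $M$ be a number field of degree at most $n$ with $|\disc M|\le y$. Let $\mathcal A$ be a non-empty set of finite order Hecke characters of $M$ whose conductors have norm at most $y^n$. There is $\delta=\delta(n)>0$ such that, for all coefficients $|\beta_{\mathfrak q}|\le1$ indexed by the primes of $M$,
\[
\frac1{\#\mathcal A}\sum_{\eta\in\mathcal A}\Bigl|\sum_{\mathrm N\mathfrak q\le y'}\beta_{\mathfrak q}\eta(\mathfrak q)\Bigr|\ll_n y'(\log y')^n\Bigl(\frac1{\#\mathcal A}+\frac1y\Bigr)^\delta .
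\]
\end{lemma}
\begin{proof}
For $\eta\ne\eta'$ in $\mathcal A$, Mellin inversion and the convexity bound \cite[Chapter 5]{IK} give
\[
\sum_{\mathfrak n}\eta(\mathfrak n)\overline{\eta'(\mathfrak n)}e^{-\mathrm N\mathfrak n/x}\ll_n y^bx^{1/2},
\]
with an integer $b=b(n)$. For $\eta=\eta'$ the sum is $\ll_n x(\log x)^n$. Put $\kappa=2b+2$ and $x=(y')^\kappa$, so that $y^bx^{1/2}\le x/y$.

By H\"older's inequality, the $\kappa$-th power of the left side of the lemma is at most
\[
\frac1{\#\mathcal A}\Bigl|\sum_{\mathrm N\mathfrak n\le x}\gamma_{\mathfrak n}\sum_\eta\alpha_\eta\eta(\mathfrak n)\Bigr|,
\]
for some $|\gamma_{\mathfrak n}|\le\kappa!$ and $|\alpha_\eta|=1$. Apply Cauchy--Schwarz in $\mathfrak n$, insert the weight $e^{-\mathrm N\mathfrak n/x}$ and expand the square. This gives the bound $\ll_n x(\log x)^n(1/\#\mathcal A+1/y)^{1/2}$.
\end{proof}

\section{The digits of a random determinant}\label{sec:digits}
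In this section we show that randomness of a matrix modulo $\pi$ bounds the determinants of all its lifts at most characters of a cube.

Let $\Pi=(\Z/p)^m$, with basis $h_1,\dots,h_m$. Put $R=\F[\Pi]$, let $I$ be the augmentation ideal, and put $x_i=h_i-1$. The monomials $x^\alpha$ with $0\le\alpha_i<p$ form a basis of $R$ and of $\Oo[\Pi]$. For $J\subset\{1,\dots,m\}$ and a matrix $\Psi$ over $R$, let $\Psi_J$ be the coefficient of $x^J=\prod_{i\in J}x_i$. For $a\in\{0,1\}^m$ let $\psi_a$ be the character of $\Pi$ with $\psi_a(h_i)=\zeta^{a_i}$. Note that
\begin{equation}\label{eq:psi}
\psi_a(x_i)=\pi a_i.
\end{equation}

\begin{definition}
A square matrix $\Phi$ over $R$ is \emph{$(C,\eps)$-bounded} if every lift $\widetilde\Phi$ of $\Phi$ to $\Oo[\Pi]$ satisfies $v_\pi(\det\psi_a(\widetilde\Phi))\le C$ for all but at most $\eps2^m$ of the $a\in\{0,1\}^m$.
\end{definition}

\subsection{One digit at a time}
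\begin{lemma}[The digit lemma]\label{lem:digit}
Let $r\ge1$ and $\eps>0$. There are $C$ and $m_0$ such that the following holds for $m\ge m_0$. Let $U\subset M_r(\F)$ be a subspace with ${}^tyUy'\neq0$ for all non-zero $y,y'\in\F^r$. Let $\Psi\in M_r(R)$ be a random matrix. Suppose that for each odd $j$ the joint law of $(\Psi_J)_{|J|=j}$ is invariant under adding elements of $U$ to the $\Psi_J$. Then $\Psi$ is $(C,\eps)$-bounded with probability at least $1-\eps$.
\end{lemma}
\begin{proof}
\emph{Step 1: exponential sums.} Let $\widetilde\Psi$ be any lift and put $B(a)=\psi_a(\widetilde\Psi)$. By \eqref{eq:psi},
\[
B(a)=\sum_J\pi^{|J|}B_J\prod_{i\in J}a_i,\qquad\text{with }B_J\equiv\Psi_J\pmod\pi.
\]
Let $j$ be odd, and let $e$ be an additive character of $M_r(\Oo/\pi^{j+1})$ which is non-trivial on $\pi^jU$. Partition $\{1,\dots,m\}$ into $j$ parts of size at least $\lfloor m/j\rfloor$. Call $J$ a \emph{transversal} if it meets each part exactly once.

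We apply Cauchy--Schwarz once in each of the $j$ groups of variables, as in \cite{Gowers}. The resulting $j$-fold difference kills every monomial which misses a part. Modulo $\pi^{j+1}$ only transversals survive, and so
\begin{equation}\label{eq:box}
\bigl|\E_a\,e(B(a))\bigr|^{2^j}\le\beta_{j,e}(\Psi):=\E_{a,a'}\,e\Bigl(\pi^j\sum_{J\text{ transversal}}\Psi_J\prod_{i\in J}(a_i-a_i')\Bigr).
\end{equation}
The right side does not depend on the lift. If $a$ and $a'$ differ in every part, then some transversal has coefficient $\pm1$, and the expectation over $\Psi$ of that term vanishes. Therefore
\begin{equation}\label{eq:beta}
\E_\Psi\,\beta_{j,e}(\Psi)\le j2^{-\lfloor m/j\rfloor}.
\end{equation}

\emph{Step 2: the corank drops.} For $B\in M_r(\Oo)$, let $r_j(B)$ be the number of elementary divisors of $B$ divisible by $\pi^j$, zero included. It depends only on $B$ modulo $\pi^j$. Let $g_j(B)$ be the indicator of $r_{j+1}(B)<r_j(B)$. We claim that
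\begin{equation}\label{eq:drop}
\E_{u\in U}\,g_j(B+\pi^ju)\ge\tfrac12\qquad\text{if }r_j(B)>0.
\end{equation}
Choose $P,Q\in\mathrm{GL}_r(\Oo)$ with $PBQ=\mathrm{diag}(D,\pi^jD')$, where $D$ is diagonal with entries of valuation less than $j$, and $D'$ has size $r_j(B)$. Add $\pi^jPuQ$ and clear the off-diagonal blocks. As $\pi^{j-1}D^{-1}$ is integral, the clearing changes the lower right block only by a multiple of $\pi^{j+1}$. So $g_j(B+\pi^ju)=1$ unless the lower right block of $PuQ$ is $-D'$ modulo $\pi$. Each entry of that block has the form ${}^tyuy'$ with $y,y'\neq0$, and is therefore uniform on $\F$. This proves \eqref{eq:drop}.

\emph{Step 3: summation.} View $g_j$ as a function on $M_r(\Oo/\pi^{j+1})$. It differs from its average over translates by $\pi^jU$ by a combination of the characters $e$ of Step 1, with coefficients of modulus at most $1$. So \eqref{eq:box} and \eqref{eq:drop} give
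\[
\E_a\,g_j(B(a))\ge\tfrac12\Pr\nolimits_a\bigl(r_j(B(a))>0\bigr)-\sum_e\beta_{j,e}(\Psi)^{1/2^j}.
\]
Fix an integer $b\ge2(r+1)/\eps$ and sum over the odd $j<2b$. The $r_j$ are non-increasing, so $\sum_jg_j\le r$, and we get
\[
\frac b2\Pr\nolimits_a\bigl(r_{2b}(B(a))>0\bigr)\le r+\sum_{j,e}\beta_{j,e}(\Psi)^{1/2^j}.
\]
The number of pairs $(j,e)$ is bounded independently of $m$. By \eqref{eq:beta}, for $m$ large the last sum is at most $1$ with probability at least $1-\eps$. In that event, for every lift, $r_{2b}(B(a))=0$ outside a proportion $\eps$ of the $a$. We may thus take $C=2br$.
\end{proof}

\subsection{Large skew-Hermitian perturbations}
For a matrix $Z$ over $R$, let $Z^*$ be its transpose with the involution $h\mapsto h^{-1}$ applied to the entries.

\begin{proposition}\label{prop:matrix}
Let $\eps>0$. There are $m$, $C$ and $t_0$ with the following property. Let $t\ge t_0$, $0\le d_0\le t/2$ and $d_1,\dots,d_t\in\{1,2\}$. Put $n=d_0+\dots+d_t$, and divide $n\times n$ matrices into blocks of sizes $d_0,\dots,d_t$. Let $\Phi^0\in M_n(R)$ be such that, modulo $I$, its first $d_0$ rows are linearly independent, and so are its first $d_0$ columns. Let $Z\in M_n(R)$ be uniformly random subject to
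\[
Z^*=-Z,\qquad Z_{ij}=0\ \text{ if $i=j$ or $ij=0$}.
\]
Then $\Phi=\Phi^0+Z$ is $(C,\eps)$-bounded with probability at least $1-\eps$.
\end{proposition}
\begin{proof}
We first study the reduction $\overline\Phi\in M_n(\F)$ of $\Phi$ modulo $I$. A non-zero vector $y=(y_0,\dots,y_t)$ in its kernel has $y_j\ne0$ for some $j\ge1$, by the hypothesis on columns. It also satisfies $d_0$ fixed independent equations, by the hypothesis on rows. This leaves at most $|\F|^{n-d_0}$ candidates.

Fix a candidate with $y_j\neq0$. The blocks $Z_{ij}$ with $i\ne0,j$ are uniform, and independent of each other and of all blocks outside row and column $j$. Hence $\overline\Phi y=0$ has probability at most $|\F|^{-(n-d_0-d_j)}$. It follows that the expected number of non-zero kernel vectors is at most $|\F|^2$. The expected number of those with at most two non-zero blocks among $y_1,\dots,y_t$ is at most $t^2|\F|^{d_0+4-(t-1)}$, which tends to $0$.

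The same applies to the transpose. So, with probability at least $1-\eps/2$, the corank $r$ of $\overline\Phi$ is bounded in terms of $\eps$, and every non-zero vector in the left or right kernel has at least three non-zero blocks of positive index. We condition on such a value of $\overline\Phi$, and we may assume $r\ge1$.

Choose $P,Q\in\mathrm{GL}_n(\F)$ with $P\overline\Phi Q=\mathrm{diag}(1_{n-r},0_r)$, and write
\[
P\Phi Q=\begin{pmatrix}B_{11}&B_{12}\\B_{21}&B_{22}\end{pmatrix},\qquad\Psi=B_{22}-B_{21}B_{11}^{-1}B_{12}\in M_r(R).
\]
The ring $\Oo[\Pi]$ is local. So the determinant of a lift of $\Phi$ is a unit times the determinant of a lift of $\Psi$. It remains to check the hypotheses of Lemma \ref{lem:digit} for $\Psi$, which we then apply with $\eps/2$.

Let $\mathcal U$ be the space of symmetric matrices over $\F$ whose $(i,j)$ block vanishes when $i=j$ or $ij=0$. Let $U$ be the space of lower right $r\times r$ blocks of the $PuQ$ with $u\in\mathcal U$. We must show that ${}^ty\,\mathcal Uy'\ne0$ for non-zero $y$ and $y'$ in the left and right kernels of $\overline\Phi$. Suppose not. Then $y_\alpha y'_\beta+y_\beta y'_\alpha=0$ whenever the coordinates $\alpha,\beta$ lie in distinct blocks of positive index. Choose three coordinates, in distinct such blocks, at which $y$ is non-zero. The three ratios $y'_\alpha/y_\alpha$ have pairwise sums zero, so they vanish, as $p$ is odd. The same relations now show that $y'$ vanishes on all blocks of positive index, a contradiction.

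Finally let $j$ be odd, and choose $u_J\in\mathcal U$ for each $J$ of size $j$. The matrix
\[
Z'=\sum_{|J|=j}u_J\prod_{i\in J}\frac{h_i-h_i^{-1}}2
\]
satisfies $(Z')^*=-Z'$ and $Z'\equiv\sum u_Jx^J\bmod I^{j+1}$. The conditional law of $Z$ is invariant under adding $Z'$. Since $B_{12}$ and $B_{21}$ have entries in $I$, adding $Z'$ changes $B_{21}B_{11}^{-1}B_{12}$ only by a matrix over $I^{j+1}$. So it translates each $\Psi_J$ with $|J|=j$ by the image of $u_J$ in $U$.
\end{proof}

\section{The cube construction}
In this section we prove Theorem \ref{thm:selmer}. We attach a matrix to a cube of characters, show that it is distributed as in Proposition \ref{prop:matrix}, and then place a typical character in a cube. Implied constants may now depend on $m$.

\subsection{The Selmer matrix}\label{sec:matrix}
We fix the following data:
\begin{itemize}
\item a finite set of primes $\Sigma_0\supset S$;
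\item an extension $F/\Q$ with group $\Pi$, ramified only at Taylor--Wiles primes, in which all primes of $\Sigma_0$ split completely;
\item a character $\chi_0$ with $\chi_0^p=1$, ramified only at $\Sigma_0$ and at Taylor--Wiles primes.
\end{itemize}
Comparing ramification gives $K\cap F=\Q$, so $\overline\rho(G_F)=\overline\rho(G_\Q)$.

For each prime $v$ split in $F$ choose a prime of $\overline\Q$ above it, and let $w$ be the prime of $F$ below that. Define the $R$-linear map
\[
\loc_v\colon H^1(F,\Tb)\to H^1(\Q_v,\Tb)\otimes R,\qquad c\mapsto\sum_{h\in\Pi}\loc_w(h^{-1}c)\otimes h.
\]
It records the localizations at all primes above $v$. The local Tate pairing on $H^1(\Q_v,\Tb)$ is symmetric, because $\Tb$ is symplectic. Extend it by $\langle y\otimes h,y'\otimes h'\rangle_v=\langle y,y'\rangle_v\,hh'^{-1}$.

For a finite set $\Sigma\supset S$ of primes split in $F$, let $\Hh(\Sigma)\subset H^1(F,\Tb)$ consist of the classes unramified outside $\Sigma$. Global reciprocity, applied to $h^{-1}c$ and $c'$ for each $h\in\Pi$, gives
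\begin{equation}\label{eq:rec}
\sum_{v\in\Sigma}\langle\loc_vc,\loc_vc'\rangle_v=0\qquad(c,c'\in\Hh(\Sigma)).
\end{equation}

\begin{lemma}\label{lem:free}
We have $\Hh(\Sigma)^\Pi=H^1(G_\Sigma,\Tb)$. The $R$-module $\Hh(\Sigma)$ is free of rank $n(\Sigma)=\frac12\sum_{v\in\Sigma}\dim H^1(\Q_v,\Tb)$.
\end{lemma}
\begin{proof}
The first claim follows from inflation--restriction, since $H^0(F,\Tb)=0$, together with \eqref{eq:TW} at the primes ramified in $F$. By \eqref{eq:S}, the map $\bigoplus_{v\in\Sigma}\loc_v$ is injective on $\Hh(\Sigma)^\Pi$. Hence it is injective on $\Hh(\Sigma)$, as $\Pi$ is a $p$-group.

By Poitou--Tate duality, over $F$ and over $\Q$, the images are their own orthogonal complements. So $\dim\Hh(\Sigma)=n(\Sigma)\#\Pi$ and $\dim\Hh(\Sigma)^\Pi=n(\Sigma)$. The ring $R$ is self-injective, so $\Hh(\Sigma)$ embeds in the injective hull $R^{n(\Sigma)}$ of its invariants. Comparing dimensions gives equality.
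\end{proof}

Fix a basis of $\Hh(\Sigma_0)$. Fix also a representative $\sigma$ of each conjugacy class of $\Gal(K/\Q)$, and a basis of $\Tb/(\sigma-1)\Tb$.

Let $q\notin\Sigma_0$ be a Kato prime split in $F$. We choose the prime $\mathfrak q$ of $\overline\Q$ above $q$ so that a Frobenius element $\Fr_{\mathfrak q}$ maps to one of the representatives $\sigma$. Evaluation at $\Fr_{\mathfrak q}$ identifies $H^1_{\rm ur}(\Q_q,\Tb)$ with $\Tb/(\sigma-1)\Tb$, and so gives it a basis. Let $e_1,\dots,e_{d(q)}$ be the dual basis of $H^1(\Q_q,\Tb)/H^1_{\rm ur}$. Choosing lifts of the $e_b$ gives coordinates on $H^1(\Q_q,\Tb)$.

By Lemma \ref{lem:free} and a count of dimensions, $\Hh(S\cup\{q\})$ surjects onto $(H^1(\Q_q,\Tb)/H^1_{\rm ur})\otimes R$. Choose once and for all classes
\[
c_{q,b}\in\Hh(S\cup\{q\})\quad\text{mapping to }e_b\otimes1\qquad(1\le b\le d(q)).
\]

A \emph{pair} $(q,\chi_q)$ consists of such a prime and a character of order $p$ and conductor $q$. The \emph{type} of the pair is the following list:
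\begin{enumerate}
\item the element $\sigma$, the values $\chi_q(v)$ for $v\in\Sigma_0$, and the exponent expressing $\chi_q$ as a power of the $p$-th power residue symbol modulo $\mathfrak q$;
\item the coordinates of $\loc_vc_{q,b}$ for $v\in\Sigma_0\cup\{q\}$, and of the images under $\loc_q$ of the basis of $\Hh(\Sigma_0)$;
\item the subspaces $\Lc_q(\chi_0\chi_q\eta)$, in coordinates, as a function of $\eta(\Fr_{\mathfrak q})$, where $\eta$ runs over the unramified characters of $G_{\Q_q}$ with $\eta^p=1$.
\end{enumerate}
There are at most $\exp(O(\#\Sigma_0))$ types. Within a type, $q$ determines $\chi_q$.

Now let $(q_1,\chi_1),\dots,(q_t,\chi_t)$ be pairs with $q_1<\dots<q_t$. Put $\chi=\chi_0\chi_1\cdots\chi_t$ and $\Sigma=\Sigma_0\cup\{q_1,\dots,q_t\}$. Consider the map
\[
\Phi\colon\Hh(\Sigma)\to\bigoplus_{v\in\Sigma}\bigl(H^1(\Q_v,\Tb)/\Lc_v(\chi)\bigr)\otimes R.
\]
The basis of $\Hh(\Sigma_0)$ and the $c_{q_j,b}$ form a basis of the source. In the target we use the unramified basis at $q_j$, as Lemma \ref{lem:local} permits. At $v\in\Sigma_0$ we use a basis depending only on $\Lc_v(\chi)$. Thus $\Phi$ is a square matrix, with blocks of sizes $d_0=n(\Sigma_0)$ and $d_j=d(q_j)$.

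For distinct $i,j\ge1$, the $b$-th column of $\Phi_{ij}$ is
\begin{equation}\label{eq:entry}
\sum_{h\in\Pi}(h^{-1}c_{q_j,b})(\Fr_{\mathfrak q_i})\otimes h.
\end{equation}
It depends only on $q_i$ and $q_j$. We call the values $\chi_i(q_j)$, for distinct $i,j\ge1$, the \emph{symbols}.

\begin{proposition}\label{prop:selmatrix}
\leavevmode
\begin{enumerate}
\item If $\Phi$ is $(C,\eps)$-bounded, then $s(\chi\overline\psi_a)\le C$ for all but at most $\eps2^m$ of the $a\in\{0,1\}^m$.
\item The types of the $t$ pairs determine the blocks $\Phi_{ij}$ with $ij=0$, and the sums $\Phi_{ij}+\Phi_{ji}^*$ for distinct $i,j\ge1$. The types and the symbols determine the blocks $\Phi_{jj}$.
\item Suppose that
\begin{equation}\label{eq:inj}
H^1(G_{\Sigma_0},\Tb)\to\textstyle\bigoplus_{j}H^1(\Q_{q_j},\Tb)\quad\text{is injective},
\end{equation}
a condition which depends only on the types. Then, modulo $I$, the first $d_0$ rows of $\Phi$ are linearly independent, and so are the first $d_0$ columns.
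\end{enumerate}
\end{proposition}
\begin{proof}
(1) Let $\mathcal S\subset H^1(F,W_\chi)$ consist of the classes which lie in $H^1_f(\Q_v,W_\chi)$ at the primes above $v\in\Sigma$ and are trivial at all other primes. Since $H^0(F,W_\chi)=0$, restriction embeds $\Sel(\chi\overline\psi_a)$ in the $\psi_a$-eigenspace of $\mathcal S$. For the same reason $\mathcal S[\pi]\subset H^1(F,\Tb)$. A class in $\mathcal S[\pi]$ is unramified outside $\Sigma$: at Taylor--Wiles primes by \eqref{eq:TW}, and elsewhere because $W_\chi$ is unramified. So $\mathcal S[\pi]\subset\ker\Phi$.

Let $\mathcal X$ be the Pontryagin dual of $\mathcal S$, with $h\in\Pi$ acting by precomposition with $h$. Then $\mathcal X/\pi$ is a quotient of the cokernel of ${}^t\Phi$ on $R^n$, where $n=n(\Sigma)$. By Nakayama's lemma, the map $R^n\to\mathcal X/\pi$ lifts to a surjection $\Oo[\Pi]^n\to\mathcal X$. Any lift of a column of ${}^t\Phi$ maps into $\pi\mathcal X$, so it can be corrected by a multiple of $\pi$ to lie in the kernel. Hence $\mathcal X$ is a quotient of the cokernel of ${}^t\widetilde\Phi$ for some lift $\widetilde\Phi$ of $\Phi$. It follows that
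\[
s(\chi\overline\psi_a)\le\len(\mathcal X\otimes_{\psi_a}\Oo)\le v_\pi(\det\psi_a(\widetilde\Phi)).
\]

(2) The types determine the restriction of $\chi$ to $G_{\Q_v}$ for $v\in\Sigma_0$, and hence the blocks with $ij=0$. At $q_j$, the character $\chi$ is $\chi_0\chi_j$ times an unramified character determined by the symbols. This gives $\Phi_{jj}$.

Now apply \eqref{eq:rec} to $c_{q_j,b}$ and $c_{q_i,b'}$. The term at $q_i$ is the $(b',b)$ entry of $\Phi_{ij}$. The term at $q_j$ is the same entry of $\Phi_{ji}^*$. The other non-zero terms are at $\Sigma_0$, and the types determine them.

(3) The reduction of $\Phi$ modulo $I$ is the matrix of $\Phi$ on $\Pi$-invariants, that is, on $H^1(G_\Sigma,\Tb)$. So \eqref{eq:inj} gives the claim for columns. For rows, it suffices that $H^1(G_\Sigma,\Tb)$ surjects onto $\bigoplus_{v\in\Sigma_0}H^1(\Q_v,\Tb)$. By Poitou--Tate duality, an element orthogonal to the image comes from a class in $H^1(G_\Sigma,\Tb)$ which is trivial at every $q_j$. Such a class vanishes by \eqref{eq:inj}.
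\end{proof}

\subsection{Equidistribution of the entries}
\begin{proposition}\label{prop:equi}
Suppose that $t\le2\LL$ and $\log|\disc F|\ll\LL^3$. Let $\exp(\LL^7)\le y_1<\dots<y_t\le X$ be starting points of cells. For each $j$ let $Q_j$ be a set of at least $y_je^{-3\LL}$ pairs, all of one type, with primes in the cell starting at $y_j$. Choose $(q_j,\chi_j)\in Q_j$ uniformly and independently.

Then, up to an error $o(1)$ in total variation, the blocks $(\Phi_{ij})_{i>j\ge1}$ are jointly uniform and independent of the symbols. The error is uniform in all the data.
\end{proposition}
\begin{proof}
These blocks and the symbols together take values in a finite abelian group of order $\exp(O(\LL^2))$. By Fourier inversion it suffices to prove the following: every character of this group which is non-trivial on some block $\Phi_{ij}$ has mean $O(\exp(-\LL^3))$.

Fix all pairs other than the $i$-th and the $j$-th, and write $q=q_j$. The character is then a product of a function of $q$ alone, a function of $q_i$ alone, and a function of $\Phi_{ij}$, $\chi_j(q_i)$ and $\chi_i(q)$. We express the last factor as a Hecke character evaluated at $\mathfrak q_i$.

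Let $\sigma$ be the element in the type of $Q_i$, and let $M=F\cdot K^{\sigma}$. This field contains $\mu_p$ and has bounded degree, and $\log|\disc M|\ll\LL^3$. We have $\Fr_{\mathfrak q_i}\in G_M$, so the prime of $M$ below $\mathfrak q_i$ has norm $q_i$. By \eqref{eq:entry}, the given character of $\Phi_{ij}$ equals $\zeta^{\lambda_q(\Fr_{\mathfrak q_i})}$, where
\[
\lambda_q(g)=\sum_{b,h}\lambda_{b,h}\bigl((h^{-1}c_{q,b})(g)\bigr).
\]
Here the $\lambda_{b,h}\colon\Tb/(\sigma-1)\Tb\to\F_p$ are additive maps, independent of $q$ and not all zero. Since $G_M$ acts on $\Tb$ through powers of $\sigma$, the function $\lambda_q$ is a homomorphism on $G_M$.

The symbol $\chi_j(q_i)$ is the value of $\chi_j$ at $\Fr_{\mathfrak q_i}$. The symbol $\chi_i(q)$ is a power, fixed by the type of $Q_i$, of the value at $\Fr_{\mathfrak q_i}$ of the Kummer character of $q^{1/p}$. So our factor is $\eta_q(\Fr_{\mathfrak q_i})$, where
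\[
\eta_q=\zeta^{\lambda_q}\cdot\eta'_q\colon G_M\to\mu_p
\]
and $\eta_q'$ is the restriction of a character of $G_{\Q(\mu_p)}$. Both are unramified outside $S\cup\{q\}$. In particular the conductor of $\eta_q$ has norm $\ll q^{[M:\Q]}$.

We claim that $\eta_q$ is ramified above $q$. Choose $h$ such that some $\lambda_{b,h}$ is non-zero. Among the primes of $F$ above $q$, the classes $h^{-1}c_{q,b}$ ramify at exactly one. The classes $h'^{-1}c_{q,b}$ with $h'\neq h$ are unramified there. Let $\tau$ generate tame inertia above that prime. The vectors $v_b=(h^{-1}c_{q,b})(\tau)$ are linearly independent over $\F$, and
\[
\lambda_q(g\tau g^{-1})=\sum_b\lambda_{b,h}(gv_b)\qquad(g\in G_F).
\]
Since $\overline\rho(G_F)$ generates $\End_\F(\Tb)$ additively, this is non-zero for some $g$.

Take $z\in G_F$ with $\overline\rho(z)=-1$. Replacing $g$ by $zg$ changes the sign of $\lambda_q(g\tau g^{-1})$. It does not change $\eta'_q(g\tau g^{-1})$, because $\det\overline\rho(z)=1$ and so $z\in G_{\Q(\mu_p)}$. As $p$ is odd, $\eta_q$ is non-trivial on one of these two inertia elements. This proves the claim.

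The characters $\eta_q$ are therefore distinct. Lemma \ref{lem:bilinear}, with $y=y_j$ and $y'=2y_i$, bounds the mean by $e^{O(\LL)}y_j^{-\delta}\ll\exp(-\LL^3)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:selmer}}
Fix $\eps>0$, and take $m$ and $C$ from Proposition \ref{prop:matrix}. We show that $s(\chi)>C$ for a proportion at most $4\eps+o(1)$ of $\Kp(X)$.

\subsubsection{Boxes}
Given $\chi\in\Kp(X)$, let $q_1<\dots<q_t$ be the Kato primes dividing $\ff_\chi$ whose cells start at or above $\exp(\LL^7)$. Let $\Sigma_0$ consist of $S$ and the other Kato primes dividing $\ff_\chi$. Let $\ell_1<\dots<\ell_m$ be the first $m$ Taylor--Wiles primes dividing $\ff_\chi$ whose cells start at or above $\exp(\LL^2)$. There is a constant $c>0$ such that all but $o(X)$ characters have the following properties:
\begin{enumerate}[(i)]
\item $\ff_\chi$ has at most $2\LL$ prime factors, and $\ff_\chi\le X(1+\LL^{-2})^{-2\LL}$;
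\item $\#\Sigma_0\le\sqrt{\LL}$, and $\ell_1,\dots,\ell_m$ exist and are at most $\exp(\LL^3)$;
\item at least $c\LL$ of the $q_j$ exceed $\exp(\LL^{20})$;
\item no cell starting at or above $\exp(\LL^2)$ contains two prime factors of $\ff_\chi$.
\end{enumerate}
Indeed, (i)--(iii) follow from Lemma \ref{lem:count} and Chebotarev's theorem for $K$. For (iv), the sum of $1/\ell$ over such a cell is $O(\LL^{-2})$. So by Lemma \ref{lem:count}(1) it fails with probability $\ll\LL^{-2}\sum_{\ell\le X}1/\ell\ll1/\LL$.

Factor $\chi$ into its components at primes. The \emph{box} of $\chi$ consists of the characters obtained by the following replacements:
\begin{itemize}
\item the component at $q_j$ is replaced by any character of order $p$ whose conductor is a prime in the same cell, with the same Frobenius class in $K$;
\item the component at $\ell_i$ is replaced by any character in $\Theta_i$. This is the set of characters of order $p$ whose conductor is a Taylor--Wiles prime in the cell of $\ell_i$, and which take the same values on $\Sigma_0$ as the original component.
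\end{itemize}
By (i) and (iv), the boxes of the characters satisfying (i)--(iv) lie in $\Kp(X)$, and any two are equal or disjoint.

Without the condition on $\Sigma_0$, there would be at least $\exp(2\LL^2/3)$ choices at $\ell_i$, by Lemma \ref{lem:cheb}. That condition splits them into at most $p^{\sqrt\LL}$ classes. After discarding $o(X)$ further characters we may thus assume
\begin{equation}\label{eq:theta}
\#\Theta_i\ge\exp(\LL^2/2)\qquad(1\le i\le m).
\end{equation}

It suffices to prove the bound in each remaining box, uniformly. A random character $\chi$ of the box is given by independent uniform choices of the $\theta_i\in\Theta_i$ and of the $(q_j,\chi_j)$. Let $\mathcal B$ be the event $s(\chi)>C$.

\subsubsection{From a box to a cube}
Choose further $\theta_i'\in\Theta_i$, uniformly and independently. Let $\mathcal E$ be the event that $\theta_i(q_j)=\theta_i'(q_j)$ for all $i$ and $j$.

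Suppose that $\theta_i\ne\theta_i'$ for all $i$. The characters $\theta_i\overline{\theta_i'}$ have coprime conductors, so they cut out a field $F$ with group $\Pi$. We choose the basis of $\Pi$ so that $\psi_a=\prod_i(\theta_i\overline{\theta_i'})^{a_i}$. The primes of $\Sigma_0$ split in $F$, and $\log|\disc F|\ll\LL^3$. The event $\mathcal E$ says that all $q_j$ split in $F$. Lemma \ref{lem:cheb} for $KF$ gives
\begin{equation}\label{eq:split}
p^{mt}\Pr(\mathcal E\mid\theta,\theta')=(1+O(\LL^{-2}))^t=1+o(1).
\end{equation}

Next we show that conditioning on $\mathcal E$ costs little. Put
\[
w_i=p^t\Pr\nolimits_{\theta_i'}\bigl(\theta_i'(q_j)=\theta_i(q_j)\text{ for all }j\bigr),
\]
so that $p^{mt}\Pr(\mathcal E\mid\chi)=w_1\cdots w_m$. The argument for \eqref{eq:split}, applied to one character, gives $\E\,w_i=1+o(1)$; the case $\theta_i=\theta_i'$ is negligible by \eqref{eq:theta}. For fixed $q_1,\dots,q_t$, the mean of $1/w_i$ over $\theta_i$ is $p^{-t}$ times the number of vectors $(\theta_i(q_j))_j$ that occur. So $\E(1/w_i)\le1$.

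It follows that $\E\bigl((w_i-1)^2/w_i\bigr)=o(1)$, and hence $w_i\to1$ in probability. Therefore
\begin{equation}\label{eq:compare}
\Pr(\mathcal B)\le2p^{mt}\Pr(\mathcal B\cap\mathcal E)+o(1).
\end{equation}

Exchanging $\theta_i$ and $\theta_i'$ preserves the measure and the event $\mathcal E$. Thus $\Pr(\mathcal B\cap\mathcal E)=\E(\mathbf 1_{\mathcal E}\,\beta)$, where $\beta$ is the proportion of $a\in\{0,1\}^m$ with
\[
s\Bigl(\chi\prod_i(\overline{\theta_i}\theta_i')^{a_i}\Bigr)>C.
\]
By \eqref{eq:theta}, the cases with $\theta_i=\theta_i'$ for some $i$ contribute $o(1)$ to \eqref{eq:compare}. In view of \eqref{eq:split}, it remains to show, for all other $\theta,\theta'$, that
\begin{equation}\label{eq:goal}
\E(\beta\mid\mathcal E,\theta,\theta')\le2\eps+o(1).
\end{equation}

\subsubsection{Conclusion}
We are now in the setting of Section \ref{sec:matrix}, with $\chi_0$ the product of the $\theta_i$ and the fixed components of the box. The $(q_j,\chi_j)$ are independent. Each is uniform among the pairs in its cell with a given $\sigma$. If the cell starts at $y_j$, there are at least $y_je^{-2\LL}$ such pairs, by Lemma \ref{lem:cheb}.

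We first check that \eqref{eq:inj} holds with probability $1-o(1)$. Let $0\ne\xi\in H^1(G_{\Sigma_0},\Tb)$. By Lemma \ref{lem:surj}, $\xi$ cuts out an extension $M/KF$ with group $\Tb$. The field $M$ is Galois over $\Q$ and has $\log|\disc M|\ll\LL^8$. Among the elements $g\in\Gal(M/\Q)$ above $(\sigma,1)\in\Gal(KF/\Q)$, the proportion with $\xi(g)\in(\sigma-1)\Tb$ is $|\F|^{-d_j}\le1/3$. By Lemma \ref{lem:cheb}, for each $j$ as in (iii) the class $\xi$ is trivial at $q_j$ with probability at most $1/2$. So \eqref{eq:inj} fails with probability at most $|\F|^{d_0}2^{-c\LL}$. This is $o(1)$, since $d_0\ll\sqrt\LL$.

There are $\exp(O(\sqrt\LL))$ types. So with probability $1-o(1)$, for every $j$ the type of $(q_j,\chi_j)$ is shared by at least $y_je^{-3\LL}$ pairs in its cell. Condition on a list of types with this property which satisfies \eqref{eq:inj}.

By Proposition \ref{prop:equi} we may, at a cost of $o(1)$, take the blocks $(\Phi_{ij})_{i>j\ge1}$ to be uniform and independent of the symbols. Condition on the symbols as well. By Proposition \ref{prop:selmatrix}(2) and (3), we then have $\Phi=\Phi^0+Z$ as in Proposition \ref{prop:matrix}. Note that $t\ge c\LL\ge\max(t_0,2d_0)$ for $X$ large.

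Hence $\Phi$ is $(C,\eps)$-bounded with probability at least $1-\eps-o(1)$. When it is, Proposition \ref{prop:selmatrix}(1) gives $\beta\le\eps$. This proves \eqref{eq:goal} and the theorem.\qed

\section{From Selmer groups to $L$-values}
In this section we transfer the main conjecture from $f$ to its twists, and deduce Theorem \ref{thm:main}. We use the notation of Section \ref{sec:kato}; in particular $\Sigma$ is now the set of primes dividing $Np\ff_\chi$.

\subsection{Twisting the main conjecture}
Let $\xi$ be a finite order character of $\Gamma$ and put $\Oo'=\Oo[\xi]$. Let $T'_\phi=T\otimes\Oo'(\phi\xi)$, with Cartier dual $W'_\phi$. Let $\Delta_\phi(\xi)$ be the image of $\Delta_\phi$ in $H^1(G_\Sigma,T'_\phi)$. Let $\Sel_{\rm str}(W'_\phi)\subset H^1(G_\Sigma,W'_\phi)$ be the group of classes which are trivial at all $v\in\Sigma$.

\begin{lemma}\label{lem:descent}
We have $\Delta_\phi(\xi)\neq0$ if and only if $\Sel_{\rm str}(W'_\phi)$ is finite. In that case $H^1(G_\Sigma,T'_\phi)$ is free of rank one over $\Oo'$, and
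\[
\len\frac{H^1(G_\Sigma,T'_\phi)}{\Oo'\Delta_\phi(\xi)}=\len\Sel_{\rm str}(W'_\phi)+\sum_{v\in\Sigma}\len H^0(\Q_v,W'_\phi).
\]
\end{lemma}
\begin{proof}
Since $p$ is odd and $H^0(\Q,\Tb)=0$, the complex $R\Gamma(G_\Sigma,T_\phi\otimes\Lambda)$ is represented by a map of free modules in degrees $1$ and $2$, compatibly with base change. By the Euler characteristic formula this map has the form $\Lambda^{b+1}\to\Lambda^b$.

Over a discrete valuation ring, consider the vector of signed maximal minors of a $b\times(b+1)$ matrix. It vanishes if the rank is less than $b$. Otherwise, by the Smith normal form, it generates the kernel multiplied by the Fitting ideal of the cokernel. Applying this at the height one primes of $\Lambda$ shows that we may take $\Delta_\phi$ to be this vector.

Now apply the same statement over $\Oo'$. By Poitou--Tate duality, the length of $H^2(G_\Sigma,T'_\phi)$ is the right side of the formula.
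\end{proof}

\begin{proposition}\label{prop:transfer}
Assume {\rm(a)} or {\rm(b)} of Theorem \ref{thm:main}. Then $u_\chi\in\Lambda^\times$ for every $\chi$ of order $p$.
\end{proposition}
\begin{proof}
\emph{Case} (b). The complexes for $\phi=1$ and $\phi=\chi$ have the same reduction modulo $\pi$, and its $H^2$ is finite. Apply the statement on minors over the discrete valuation ring $\F\llbracket\Gamma\rrbracket$. It shows that $\Delta_1$ and $\Delta_\chi$ have non-zero reductions, which agree up to a unit.

The class $e_\chi u_\chi\Delta_\chi$ is integral and $e_\chi\Delta_\chi\not\equiv0\bmod\pi$, so $u_\chi\in\Lambda$. The classes $e_1u_1\Delta_1$ and $e_\chi u_\chi\Delta_\chi$ are twists of one Euler system, so they have the same reduction. Hence $u_\chi$ is congruent to a unit modulo $\pi$.

\emph{Case} (a). Let $\xi$ have large order, and let $\varpi$ be a uniformizer of $\Oo'$. Note that $v_\varpi(\pi)$ tends to infinity with the order of $\xi$. Below, ``bounded'' means bounded independently of $\xi$.

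Twisting the Euler system of Theorem \ref{thm:kato}(3) by $\phi\xi$ gives an Euler system $c^\phi$ for $T'_\phi$. The systems $c^1$ and $c^\chi$ agree modulo $\pi$. The bottom class is $c^\phi_\Q=\xi(e_\phi u_\phi)\Delta_\phi(\xi)$, which is non-zero by Weierstrass preparation. Put
\[
\partial_\phi=\len\bigl(H^1(G_\Sigma,T'_\phi)/\Oo'c^\phi_\Q\bigr)-\len\Sel_{\rm str}(W'_\phi).
\]
By Lemma \ref{lem:descent},
\begin{equation}\label{eq:partial}
\partial_\phi=v_\varpi(\xi(u_\phi))+v_\varpi(\xi(e_\phi))+\sum_{v\in\Sigma}\len H^0(\Q_v,W'_\phi).
\end{equation}

The last two terms are bounded and independent of $\phi$. For the first this follows from $e_1\equiv e_\chi\not\equiv0\bmod\pi$. For the second, choose $g\in G_{\Q_v}$ which is trivial on $\Tb$, lies in $\ker\chi$, and has non-trivial image in $\Gamma$. Then $g-1$ acts on $W'_\phi$ as $\xi(g)^{-1}-1$ plus a multiple of $p$, and $v_\varpi(\xi(g)-1)$ is bounded. So $H^0(\Q_v,W'_\phi)$ is killed by a bounded power of $\varpi$. It therefore equals $H^0(\Q_v,W'_\phi[\pi])$, which does not depend on $\phi$. As $u_1$ is a unit, $\partial_1$ is bounded.

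We now use the theory of Kolyvagin systems \cite{MR04} for $T'_\phi$ with the canonical Selmer structure. The group $\mathrm{SL}_2(\Z_p)$ is topologically perfect for $p\ge5$. So $G_{\Q^{\rm ab}}$ contains an element $\tau$ acting on $T$ as $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$, and an element acting as $-1$. This gives the hypotheses of \cite[Section 3.5]{MR04}. The Selmer group and its dual are $H^1(G_\Sigma,T'_\phi)$ and $\Sel_{\rm str}(W'_\phi)$, and the core rank is one. We need three facts from \cite{MR04}.
\begin{itemize}
\item Kolyvagin systems form a free $\Oo'$-module of rank one. The system $\kappa$ attached to $c^\phi$ is $\varpi^{\partial_\phi}$ times a generator (Theorems 3.2.4, 5.2.10 and 5.2.14, and Proposition 5.2.9).
\item Call $n$ a core vertex if the dual Selmer group of $\Tb$, modified at $n$, vanishes. At a core vertex, the class of a generator modulo $\varpi^a$ is a basis of a free $\Oo'/\varpi^a$-module of rank one (Corollary 4.5.2).
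\item Fix $a$, and use only primes which are Kolyvagin primes modulo a sufficiently high power of $p$. Then the $\kappa_n$ modulo $\varpi^a$ are obtained by a unitriangular substitution from the derivative classes. The derivative class at $n$ restricts to the image of $D_nc^\phi_{\Q(n)}$ in $H^1(\Q(n),T'_\phi/\varpi^a)$ (Appendix A). Here $\Q(n)$ is the maximal $p$-extension in $\Q(\mu_n)$ and $D_n$ is Kolyvagin's operator.
\end{itemize}

Let $M$ be the field cut out by $T/p^j$, $\mu_{p^j}$ and $\chi$, with $j$ large in terms of $\xi$ and $a$. Let $\mathcal N$ be the set of square-free products of sufficiently large primes whose Frobenius in $M$ is conjugate to $\tau$. These are Kolyvagin primes for both $T'_1$ and $T'_\chi$.

We claim that $\mathcal N$ contains a core vertex for each $\phi$. Suppose that $n\in\mathcal N$ is not one. As the core rank is one, we can pick non-zero classes in both the modified Selmer group of $\Tb$ and its dual. By Lemma \ref{lem:surj}, each takes a value in $(\tau-1)\Tb$ on only a proportion $1/|\F|$ of the coset $\tau G_M$. Chebotarev's theorem thus gives a new prime in $\mathcal N$ at which both are non-trivial. Adjoining it to $n$ lowers the dimension of the dual Selmer group \cite[Lemma 4.1.7]{MR04}, and the claim follows by induction.

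Restriction to $\Q(n)$ is injective, because $H^0(\Q(n),\Tb)=0$. The three facts therefore give
\[
a\le\partial_\phi\iff D_nc^\phi_{\Q(n)}=0\text{ in }H^1(\Q(n),T'_\phi/\varpi^a)\text{ for all }n\in\mathcal N.
\]
For $a\le v_\varpi(\pi)$ the right side is the same for $\phi=1$ and $\phi=\chi$. Since $\partial_1<v_\varpi(\pi)$, we get $\partial_\chi=\partial_1$.

By \eqref{eq:partial}, $\xi(u_\chi)$ is then a unit for all $\xi$ of large order. As $u_\chi\in\Lambda[1/p]$, Weierstrass preparation shows that its $\mu$- and $\lambda$-invariants vanish.
\end{proof}

\subsection{Valuation of the central values}
\begin{proposition}\label{prop:value}
Assume {\rm(a)} or {\rm(b)}, and let $\chi$ have order $p$. If $s(\chi)<\infty$, then $L(f,\chi,k/2)\ne0$ and
\[
v_\pi\bigl(L(f,\chi,k/2)/\Omega_f^+\bigr)=s(\chi)+\sum_{\ell\mid\ff_\chi}d(\ell)+O(1),
\]
with an implied constant independent of $\chi$.
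\end{proposition}
\begin{proof}
Let $H^1_s$ be the quotient of $H^1(\Q_p,T_\chi)$ by its Bloch--Kato subgroup. It is free of rank one. Poitou--Tate duality gives an exact sequence
\[
H^1(G_\Sigma,T_\chi)\to H^1_s\to\Sel(\overline\chi)^\vee\to\Sel_{\rm str}(W_{\overline\chi})^\vee\to0.
\]
Since $s(\overline\chi)=s(\chi)<\infty$, Lemma \ref{lem:descent} applies with $\xi=1$. The first map has finite cokernel, so it is injective. By Proposition \ref{prop:transfer}, $z_\chi$ is a unit multiple of $\Delta_\chi$. Its image $z$ in $H^1_s$ is therefore non-zero, and
\[
\len(H^1_s/\Oo z)=s(\chi)+\sum_{v\in\Sigma}\len H^0(\Q_v,W_{\overline\chi}).
\]
For $\ell\mid\ff_\chi$ with $\ell\nmid Np$, the inertia invariants of $W_{\overline\chi}$ are $\Tb$. So the term at $\ell$ is $d(\ell)$.

The dual exponential is injective on $H^1_s$, and Theorem \ref{thm:kato}(2) gives its value on $z$. Three quantities remain: the lattice $\exp^*(H^1_s)$, the terms at $v\mid Np$, and the Euler factors at $v\mid Np$, which are non-zero at $k/2$. They depend only on the restrictions of $\chi$ to the $G_{\Q_v}$ with $v\mid Np$. There are finitely many possibilities for these restrictions, so they contribute $O(1)$.
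\end{proof}

\subsection{Proof of the main theorem}
\begin{proof}[Proof of Theorem \ref{thm:main}]
By Theorem \ref{thm:selmer}, $s(\chi)<\infty$ for a proportion $1-o(1)$ of $\Kp(X)$.

In case (c) we use \cite[Theorem 3.1]{BT}. It states, for every prime $p$, that a CM newform of even weight on $\Gamma_1(N')$ whose central Bloch--Kato Selmer group with rational coefficients vanishes has non-zero central value. We apply it to the newform attached to the twist of $f$ by $\chi$. Its $L$-function differs from $L(f,\chi,s)$ by finitely many Euler factors, which are finite and non-zero at $k/2$.

In cases (a) and (b), Theorem \ref{thm:selmer} and Proposition \ref{prop:value} give the non-vanishing and \eqref{eq:size}. By Chebotarev's theorem for $K$,
\[
\sum_{\ell\le X,\ \ell\equiv1\,(p)}\frac{(p-1)d(\ell)^i}{\ell}=A_i\LL+O(1).
\]
So Lemma \ref{lem:count}(2) gives the Gaussian law for $\sum_{\ell\mid\ff_\chi}d(\ell)$. By \eqref{eq:size} the same law holds for \eqref{eq:gauss}.
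\end{proof}

\section{On the hypotheses and the constants}\label{sec:hyp}
In this section we verify the hypotheses of Theorem \ref{thm:main} in concrete cases, and prove Theorem \ref{thm:E}.

\subsection{Admissible primes}
For all but finitely many $p$, the ring $\Oo_f$ is unramified and the traces of $\overline\rho$ generate $\F$. If moreover $\overline\rho$ is absolutely irreducible, then its image generates $\End_\F(\Tb)$ additively, by Wedderburn's theorem.

If $f$ has no complex multiplication, then the image of $\rho$ contains $\mathrm{SL}_2(\Z_p)$ for all but finitely many $p$ \cite{Ribet}. So almost every $p$ is admissible.

Suppose that $f$ has complex multiplication by a field with ring of integers $\mathfrak o$, and that $p\nmid2N$. The inertia groups above $p$ act on $\Tb$ through $(\mathfrak o/p)^\times$, by the two characters $x^{k/2}\bar x^{1-k/2}$ and $\bar x^{k/2}x^{1-k/2}$. Both equal $-1$ at $x=-1$. They are distinct, since $x/\bar x$ runs over a cyclic group of even order and $k-1$ is odd. So $\overline\rho$ is absolutely irreducible and has $-1$ in its image. Again almost every $p$ is admissible, and for an elliptic curve every $p\nmid2N$ is.

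\subsection{Arithmetic instances}
\begin{proof}[Proof of Theorem \ref{thm:E}]
In case (1), the image of $\rho$ is $\mathrm{GL}_2(\Z_p)$, because $p\ge5$. For a good ordinary prime $p\ge5$ with this image, Burungale, Castella and Skinner \cite{BCS} proved Mazur's main conjecture integrally. It is equivalent to Kato's \cite[Section 17.13]{Kato}. So (a) holds.

In case (2), $\overline\rho$ is surjective by \cite[Theorem 4]{Mazur}, and ordinary primes fall under (1). At a supersingular prime $p\geq5$ of a semistable curve, Kato's main conjecture is a case of \cite[Theorem A]{CLW}; see also \cite{BSTW}. So (a) holds again.

Case (3) is an instance of (c). Finally, for a curve without complex multiplication, the primes in (1) have density one by Serre's theorems \cite{Serre72,Serre81}.
\end{proof}

In cases (1) and (2) we have $\overline\rho(G_{\Q(\mu_p)})=\mathrm{SL}_2(\F_p)$. This group has order $p^3-p$ and contains $p^2-1$ non-trivial unipotent elements. This gives the constants in \eqref{eq:meanvar}. We end with two further instances.
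\begin{enumerate}
\item Let $f$ have any even weight and no complex multiplication. The recent preprint \cite[Theorems A and 5.7]{Xu} proves the main conjecture at ordinary primes $p\ge5$ with $p\nmid N$ and large image. With this input, Theorem \ref{thm:main} applies at all but finitely many ordinary primes of $f$.
\item Let $p$ be an odd good ordinary prime for $E$, with $\rho$ surjective, $a_p(E)\not\equiv1\bmod p$, and $L(E,1)/\Omega_E^+$ a $p$-adic unit. The cyclotomic $p$-adic $L$-function is then a unit, so \cite[Theorem 17.4]{Kato} gives (b). For example, $X_0(11)$ has $a_3=-1$ and $L(E,1)/\Omega_E^+=1/5$, and its $3$-adic representation is surjective. Hence $100\%$ of its cubic Dirichlet twists have non-zero central value.
\end{enumerate}

\end{document}
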